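\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[algoruled,noend,linesnumbered]{algorithm2e}
\usepackage{times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\val}{\operatorname{val}}
\newcommand{\NSW}{\mathrm{NSW}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{Market Prices, the Configuration LP, \\ and a 1.35-Approximation for Nash Social Welfare}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the division of indivisible items among agents with additive valuations so as to maximize the Nash social welfare (NSW). We prove two results.
\begin{itemize}
\item There is a deterministic polynomial-time $1.35$-approximation algorithm. The best previous factor, due to Viswanathan \cite{Vis26a}, is smaller than $e^{1/e}\approx 1.4447$ by roughly $10^{-80}$.
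\item The integrality gap of the configuration LP is at most $1.35$. The gap of the spending-restricted program of Cole et al.\ \cite{CDG17} is known to be exactly $e^{1/e}$.
\end{itemize}
The algorithm rounds the configuration LP with the help of an integral market equilibrium. The equilibrium tells us which items are large and puts a common price on the small ones. It also provides a fallback: an agent who is left with too little by the rounding is returned to the equilibrium along an alternating path, at a cost that is linear in the prices.
\end{abstract}

\section{Introduction}

Cole and Gkatzelis \cite{CG15} showed that the Nash social welfare (NSW), the geometric mean of the agents' values, can be approximated within a constant factor when items are indivisible and valuations are additive. Their algorithm rounds a spending-restricted market equilibrium. Cole, Devanur, Gkatzelis, Jain, Mai, Vazirani and Yazdanbod \cite{CDG17} proved that its approximation factor is exactly $2$. They also gave a convex program for this equilibrium, with integrality gap between $e^{1/e}$ and $2$. Barman, Krishnamurthy and Vaish \cite{BKV18} then reached the factor $e^{1/e}+\eps$ with an integral equilibrium that is price envy-free up to one item. Feng and Li \cite{FL25} obtained the same factor from the configuration LP, even for agents with unequal weights, and Feng, Hu and Li \cite{FHL26} gave a constructive proof that the gap of the spending-restricted program is exactly $e^{1/e}$.

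The factor $e^{1/e}$ was first beaten by Viswanathan \cite{Vis26a}, whose randomized rounding of the configuration LP improves it by a constant estimated at $10^{-80}$ (see \cite{AVY26}). In the other direction, the problem is NP-hard to approximate within any factor below $\sqrt{8/7}\approx1.069$ \cite{GHM24}, or below $1.076$ assuming the Unique Games Conjecture \cite{Vis26b}. The integrality gap of the configuration LP is at least $2^{1/4}\approx1.189$ \cite{BFH26}. In this paper we lower both the approximation factor and the upper bound on this gap to $1.35$ (Theorem~\ref{thm:main}).

The factor $e^{1/e}$ arises when a $1-1/e$ fraction of the agents hold one enormously valuable item each, while the small items are spread evenly over everybody. The small items held by the lucky agents are wasted. The natural remedy is to round the large items with negative correlation, and to pass the small items of the agents who receive a large one to those who do not. This is the plan of \cite{Vis26a}, which builds on the work of Kalaitzis et al.\ \cite{KMN15} on budgeted allocation, and we follow it as well. It faces two obstacles. The agents need not agree on which items are large, and a single agent who ends up with nothing brings the NSW down to zero. In \cite{Vis26a} these obstacles are overcome for instances that are extremely close to the worst case, which is why the gain is so small.

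We overcome them on all instances by using the equilibrium of \cite{BKV18} as a reference point. Its prices decide which items are large. The small items that an agent holds in the equilibrium form her \emph{reserve}. We round the LP to a matching of the large items. Matched agents give up their reserves, while unmatched agents keep theirs and claim released items according to the LP. If an unmatched agent is still too poor, we undo the alternating path that took away her large item. This can make other agents too poor in turn. However, every claim is credited at no more than a fixed multiple of the item's price, so the whole cascade is paid for by a linear charge. The analysis then reduces to a few inequalities about a single agent.

The remaining tools are standard. We use pipage rounding \cite{AS04,GKPS06} together with the convexity of multilinear extensions along exchange directions \cite{CCPV11}, and the $1-1/e$ bound for giving an item to its highest claimant \cite{FGMS11}. Alternating paths between two matchings were used for the NSW, in a different way, in \cite{GHV21}.

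\section{Preliminaries}\label{sec:prelim}

There is a set $N$ of $n$ agents and a set $M$ of items. Agent $i$ has a rational value $v_{ij}\ge0$ for item $j$, and $v_i(S)=\sum_{j\in S}v_{ij}$. We use the same notation for sums of prices and weights. For an allocation $X=(X_i)_{i\in N}$, let
\[ \textstyle \val(X)=\sum_i \ln v_i(X_i), \qquad \NSW(X)=e^{\val(X)/n}. \]
We assume that each item has positive value for some agent. We also assume that some allocation has positive NSW, which can be tested by bipartite matching.

\paragraph{The configuration LP:}
This program has a variable $y_{iS}\ge 0$ for every agent $i$ and every set $S$ with $v_i(S)>0$, called a \emph{configuration} of $i$:
\[ \textstyle \max\ \val(y)=\sum_{i,S}y_{iS}\ln v_i(S) \quad\text{s.t.}\quad
\forall i,\ \sum_S y_{iS}=1, \qquad \forall j,\ \sum_i\sum_{S\ni j}y_{iS}\le1 . \]
Let $\LP$ denote its optimal value. Then $e^{\LP/n}$ is an upper bound on the optimal NSW. The integrality gap is the supremum, over all instances, of the ratio of the two.

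\begin{lemma}[{\cite[Theorem 2.1]{FL25}}]\label{lem:FL}
For every $\eps>0$, a feasible rational solution $y$ with $\val(y)\ge\LP-n\ln(1+\eps)$, given as a list of its nonzero entries, can be computed in time polynomial in the input size and $1/\eps$.
\end{lemma}

\paragraph{Integral equilibria:}
The other result that we import is the guarantee of the algorithm of Barman, Krishnamurthy and Vaish, run on values rounded up to powers of $1+\eps$.

\begin{lemma}[{\cite[Sections 4 and 5]{BKV18}}]\label{lem:BKV}
For every sufficiently small $\eps>0$, one can compute, in time polynomial in the input size and $1/\eps$, values $v'_{ij}\in[v_{ij},(1+\eps)v_{ij}]$, a partition $A=(A_i)_{i\in N}$ of $M$, and prices $p_j>0$ with the following properties. Every $j\in A_i$ maximizes $v'_{ij}/p_j$ over $M$. For all agents $i,k$ with $A_k\neq\emptyset$, some $j\in A_k$ satisfies $p(A_k\setminus\{j\})\le(1+3\eps)\,p(A_i)$.
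\end{lemma}

We call $(A,p)$ a \emph{normalized equilibrium} if $A$ is a partition of $M$, the prices are positive, and every bundle $A_i$ has a designated item $\ell_i$ such that
\begin{equation}\label{eq:eq}
v_{ij}\le p_j\ \text{ for all } j, \qquad v_{ij}=p_j\ \text{ for } j\in A_i, \qquad p(A_i\setminus\{\ell_i\})\le 1\le p(A_i).
\end{equation}
Scaling an agent's values affects neither approximation factors nor integrality gaps. The next lemma, proved in Appendix~\ref{app:norm}, therefore lets us assume that a normalized equilibrium is given.

\begin{lemma}\label{lem:norm}
In time polynomial in the input size and $1/\eps$, we can multiply each $v_{ij}$ by a factor in $[\frac1{1+3\eps},1+\eps]$, scale each agent's values, and find a normalized equilibrium of the resulting instance.
\end{lemma}

\paragraph{Large items and reserves:}
From now on we fix a normalized equilibrium $(A,p)$, a feasible solution $y$ of the configuration LP, and the constants
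\[ U=2.7,\qquad c=0.6,\qquad \eta=e^{-c},\qquad s=1-1/e. \]
Agent $i$ is \emph{rich} if $p(A_i)>U$, and \emph{modest} otherwise. The items $\ell_i$ of the rich agents are \emph{large}, and $B$ denotes the set of large items. The \emph{reserve} of agent $i$ is $T_i=A_i\setminus B$, and $u_i=p(T_i)=v_i(T_i)$. The reserves partition $M\setminus B$. By \eqref{eq:eq},
\[ u_i\in[1,U]\ \text{ if $i$ is modest}, \qquad u_i\in[0,1]\ \text{ and }\ p_{\ell_i}>U-u_i\ge1.7\ \text{ if $i$ is rich}. \]

\section{From configurations to matchings and claims}\label{sec:frac}

\subsection{A fractional matching of the large items}

If a configuration $S$ of agent $i$ contains a large item $j$ with $v_{ij}\ge1$, we pick one such item and say that $S$ is \emph{anchored} at $j$. Otherwise $S$ is \emph{open}. Let $\bar z_{ij}$ be the sum of $y_{iS}$ over the configurations of $i$ anchored at $j$. This is a fractional matching of agents to large items, but it may not cover the large items fully. To correct this, we let each rich agent $i$ follow the LP only to an extent $\theta_i$, and keep $\ell_i$ otherwise.

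\begin{lemma}\label{lem:theta}
We can compute in polynomial time a vector $\theta\in[0,1]^N$, with $\theta_i=1$ for all modest $i$, such that
\[ z_{ij}=\theta_i\bar z_{ij}+(1-\theta_i)\cdot\mathbf 1[\,i\text{ is rich and }j=\ell_i\,] \]
satisfies $\sum_i z_{ij}=1$ for every $j\in B$.
\end{lemma}
\begin{proof}
The requirement is that $\theta_k=\sum_i\theta_i\bar z_{i\ell_k}$ for every rich agent $k$. Since $\sum_i\bar z_{ij}\le1$, the right-hand sides define a continuous map from the cube of the rich agents' coordinates to itself. This map has a fixed point. The conditions are linear, so a fixed point can be found by linear programming.
\end{proof}

For an open configuration $S$ of $i$, let $\hat y_{iS}=\theta_iy_{iS}$. Sums involving $\hat y$ always range over open configurations. Define
\[ \textstyle q_i=\sum_S\hat y_{iS}=1-\sum_{j\in B} z_{ij}, \qquad\text{and}\qquad x_j=\sum_{S\ni j}\hat y_{kS}\quad\text{for } j\in T_k . \]
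Thus $q_i$ is the extent to which $i$ is unmatched, and $0\le x_j\le q_k$ for $j\in T_k$.

\subsection{Claims}

An unmatched agent $i$ will be given an open configuration $S$, and will claim the items of $C_{iS}=S\setminus(B\cup T_i)$. Let $Y_{iS}=v_i(C_{iS})$ and $\bar u_i=\max\{u_i,\eta\}$, and put
\[ b_i=\ln\bar u_i-c(\bar u_i-u_i), \qquad G_{iS}=\min\bigl\{cY_{iS},\ \ln(1+Y_{iS}/\bar u_i)\bigr\}. \]
The \emph{weight} of her claim on $j\in C_{iS}$ is $\omega_{iS}(j)=G_{iS}\,v_{ij}/Y_{iS}$. The weight is $0$ if $j\notin C_{iS}$ or $Y_{iS}=0$. The weights sum to $G_{iS}$, and
\begin{equation}\label{eq:cap}
\omega_{iS}(j)\le c\,v_{ij}\le c\,p_j .
\end{equation}
The weights give a linear lower bound on the logarithm of her value, provided that this logarithm is truncated from below at $-c=\ln\eta$.

\begin{lemma}\label{lem:weights}
For every $W\subseteq C_{iS}$ we have $\ b_i+\omega_{iS}(W)\le\max\{\ln v_i(T_i\cup W),\,-c\}$.
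\end{lemma}
\begin{proof}
The function $m(t)=\min\{ct,\ln(1+t/\bar u_i)\}$ is concave and $m(0)=0$. Hence $\omega_{iS}(W)\le m(t)$ for $t=v_i(W)$. If $u_i\ge\eta$, then $b_i+m(t)\le\ln(u_i+t)$. Otherwise, let $\delta=\eta-u_i$, so that $b_i=-c-c\delta$. If $t\le\delta$, then $b_i+m(t)\le-c$. If $t>\delta$, the subadditivity of $m$ gives
\[ b_i+m(t)\le b_i+c\delta+\ln\bigl(1+(t-\delta)/\eta\bigr)=\ln(u_i+t). \qedhere \]
\end{proof}

\section{Rounding and repairing}\label{sec:round}

An \emph{outcome} consists of a matching $\sigma$ of agents to large items that covers $B$ and uses only pairs with $z_{ij}>0$, together with an open configuration $S_i$ for each unmatched agent $i$. Let $\xi_i=\max\{0,\ c(u_i-1)-\ln u_i\}$ for modest agents, and $\xi_i=0$ for rich agents. The \emph{score} of an outcome is
\[ \Psi=\sum_{i\text{ matched}}\bigl(\ln v_{i\sigma(i)}-\xi_i\bigr)+\sum_{i\text{ unmatched}}b_i+\sum_{k\text{ matched}}\ \sum_{j\in T_k}\ \max_{i\text{ unmatched}}\omega_{iS_i}(j), \]
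where an empty maximum is $0$. We first find an outcome with a high score. We then turn it into an allocation whose value is at least that score.

\subsection{Finding an outcome with a high score}

For $0\le x\le q\le1$, let
\[ P(q,x)=s(1-x)-(1-q)(1-e^{x-1}). \]
This is nonnegative, because $1-q\le1-x$ and $1-e^{x-1}\le s$. Our target score is
\[ \Psi^*=\sum_{i,j}z_{ij}(\ln v_{ij}-\xi_i)+\sum_iq_ib_i+s\sum_{i,S}\hat y_{iS}G_{iS}-c\sum_k\sum_{j\in T_k}p_j\,P(q_k,x_j). \]
The third term credits every claim as if it succeeded with probability $s$. The last term charges each agent for the claims that fail because she keeps her reserve.

\begin{lemma}\label{lem:round}
An outcome with $\Psi\ge\Psi^*$ can be computed deterministically in polynomial time.
\end{lemma}
\begin{proof}
Consider fractional matchings $z'$ that cover $B$ fully and are supported within the support of $z$. Write $q'_i=1-\sum_jz'_{ij}$, and require that $q'_i=0$ whenever $q_i=0$. Let each agent $i$ independently be \emph{active} with probability $q'_i$. An active agent draws $S_i$ with $\Pr[S_i=S]=\hat y_{iS}/q_i$. Let $Z_{ij}=\omega_{iS_i}(j)$ if $i$ is active, and $Z_{ij}=0$ otherwise. Define
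\[ \Phi(z')=\sum_{i,j}z'_{ij}(\ln v_{ij}-\xi_i)+\sum_iq'_ib_i+\sum_k\sum_{j\in T_k}(1-q'_k)\,\E\Bigl[\max_{i\ne k}Z_{ij}\Bigr]. \]
Each maximum is over independent variables with polynomial-size supports, so $\Phi$ can be evaluated in polynomial time.

We first show that $\Phi(z)\ge\Psi^*$. Fix $j\in T_k$, and let $X=1-x_j$ and $\Omega_j=\sum_{i\ne k}\E[Z_{ij}]$. The LP constraint for $j$ gives $\sum_{i\ne k}\Pr[Z_{ij}>0]\le X$. By \eqref{eq:cap}, $\Omega_j\le cp_jX$. For $t\ge0$, let $\rho(t)=\sum_{i\ne k}\Pr[Z_{ij}>t]\le X$. If $X>0$, independence and concavity give
\[ \Pr\Bigl[\max_{i\ne k}Z_{ij}>t\Bigr]\ \ge\ 1-e^{-\rho(t)}\ \ge\ \frac{1-e^{-X}}{X}\,\rho(t). \]
Integrating over $t$, we get
\[ (1-q_k)\,\E\Bigl[\max_{i\ne k}Z_{ij}\Bigr]\ \ge\ s\,\Omega_j-\frac{P(q_k,x_j)}{X}\,\Omega_j\ \ge\ s\,\Omega_j-c\,p_jP(q_k,x_j). \]
If $X=0$, the first and last expressions are both zero. Since $\sum_j\Omega_j=\sum_{i,S}\hat y_{iS}G_{iS}$, summing over $j$ gives $\Phi(z)\ge\Psi^*$.

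Next, we make $z'$ integral without decreasing $\Phi$, starting from $z'=z$. The last term of $\Phi$ is multilinear in $q'$, and its mixed second derivatives are nonpositive. Indeed, consider the summand for $j\in T_k$. For two agents other than $k$, the sign follows from the submodularity of the maximum. For $k$ and another agent, it follows from the monotonicity of the maximum. Hence $\Phi$ is convex along every line on which $q'$ is constant, or on which one coordinate of $q'$ increases, another decreases, and the rest are constant.

In the graph of the fractional entries of $z'$, no item has degree one. If this graph has an edge, it therefore contains a cycle, or a path between two agents of degree one. Add $+t$ and $-t$ alternately along the cycle or path. On a cycle, $q'$ does not change. On a path, only the two end agents are affected, and in opposite directions. The row sum of an end agent equals her single fractional entry, so it stays in $[0,1]$, and an agent with $q'_i=0$ is never an end agent. By convexity, we can move $t$ in one of the two directions until some entry becomes $0$ or $1$, without decreasing $\Phi$. After polynomially many steps, $z'$ is a matching $\sigma$.

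At that point $\Phi$ is the expected score of $\sigma$ with independently drawn configurations $S_i$. We fix these one at a time by the method of conditional expectations.
\end{proof}

\subsection{Repairing along alternating paths}

An outcome suggests the following tentative allocation. A matched agent $k$ receives only $\sigma(k)$. Each item of her reserve goes to an unmatched agent whose claim on it has the largest weight, if that weight is positive. An unmatched agent $i$ receives $T_i\cup W_i$, where $W_i$ is the set of items that she wins in this way. A rich agent may have an empty reserve and win nothing, so this allocation has to be repaired.

Let $\sigma_0$ be the matching that gives $\ell_i$ to each rich agent $i$. Both $\sigma$ and $\sigma_0$ cover $B$, so their symmetric difference consists of disjoint cycles and of paths whose two ends are agents. Each path joins a modest agent who is matched in $\sigma$, its \emph{head}, to a rich agent who is unmatched in $\sigma$, its \emph{tail}. Every unmatched rich agent is the tail of exactly one path.

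To \emph{restore} a path with head $h$, we give every rich agent $i$ on the path her item $\ell_i$, we give $T_h$ to $h$, and we remove the items of $T_h$ from all the sets $W_i$. The repair procedure is as follows:
\begin{quote}
As long as some path has not been restored and its tail $r$ has $v_r(T_r\cup W_r)<\eta$, restore that path. At the end, give out any unallocated items arbitrarily.
\end{quote}

\begin{lemma}\label{lem:repair}
The repair procedure returns an allocation $X$ with $\val(X)\ge\Psi$.
\end{lemma}
\begin{proof}
Each path is restored at most once, and no item is ever held by two agents. Let $W_i^*$ be the final set $W_i$, let $H$ be the set of heads of restored paths, and write $\omega_i$ for $\omega_{iS_i}$. Initially, $\sum_i\omega_i(W_i)$ equals the last term of $\Psi$. By \eqref{eq:cap}, restoring a path with head $h$ lowers this sum by at most $cu_h$. Therefore
\begin{equation}\label{eq:score}
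\Psi\le\sum_{i\text{ matched}}\bigl(\ln v_{i\sigma(i)}-\xi_i\bigr)+\sum_{i\text{ unmatched}}\bigl(b_i+\omega_i(W^*_i)\bigr)+\sum_{h\in H}cu_h .
\end{equation}
We compare the right-hand side with $\val(X)$, one group of agents at a time.

A matched agent who is not on a restored path has value at least $v_{i\sigma(i)}$, and $\xi_i\ge0$. An unmatched agent who is not on a restored path has $v_i(T_i\cup W_i^*)\ge\eta$, either because she is modest or because the procedure has stopped. By Lemma~\ref{lem:weights}, $\ln v_i(X_i)\ge b_i+\omega_i(W_i^*)$.

Now consider a restored path with head $h$ and tail $r$, and let $J$ be its set of items. When the path was restored, Lemma~\ref{lem:weights} gave $b_r+\omega_r(W_r)\le-c$, and $W_r$ has not grown since. As $v_{ij}\le p_j$, the agents on the path contribute at most
\[ \textstyle \sum_{j\in J}\ln p_j-\xi_h-c+cu_h\ \le\ \sum_{j\in J}\ln p_j+\ln u_h \]
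to \eqref{eq:score}, by the definition of $\xi_h$. In $X$, the head holds $T_h$, and each of the other agents on the path holds an item of $J$ that she values at its price. So they contribute at least this much to $\val(X)$.
\end{proof}

\section{A 1.35-approximation for the Nash social welfare}\label{sec:analysis}

Algorithm~\ref{alg:main} puts the pieces together. Its last step matters, since neither of the two candidate allocations is shown to be good enough on its own.

\begin{algorithm}[h]
Perturb the instance and compute a normalized equilibrium $(A,p)$ (Lemma~\ref{lem:norm}, with $\eps=10^{-4}$)\;
Compute a solution $y$ of the configuration LP of the perturbed instance (Lemma~\ref{lem:FL}, same $\eps$)\;
Compute the fractional matching $z$ and the weights of the claims (Section~\ref{sec:frac})\;
Find an outcome with score at least $\Psi^*$ (Lemma~\ref{lem:round})\;
Repair its tentative allocation to obtain $X$ (Lemma~\ref{lem:repair})\;
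Return the better of $A$ and $X$\;
\caption{Rounding with reserves.}\label{alg:main}
\end{algorithm}

\begin{theorem}\label{thm:main}
Algorithm~\ref{alg:main} is deterministic, runs in polynomial time, and returns an allocation whose NSW is at least $e^{\LP/n}/1.35$. In particular, its approximation factor and the integrality gap of the configuration LP are both at most $1.35$.
\end{theorem}

The analysis uses the following constants, which play no role in the algorithm:
\[ \varphi=0.46,\quad \lambda=1-\varphi,\quad \tau=0.29,\quad K=\ln(1/\tau)-1,\quad \beta=\varphi s,\quad \mu=\tau+\beta c . \]
We will bound a convex combination of the two candidates.

\begin{lemma}\label{lem:main}
For every feasible $y$, we have $\ \lambda\val(A)+\varphi\,\Psi^*\ge\val(y)-0.299\,n$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:round}, \ref{lem:repair} and \ref{lem:main}, $\max\{\val(A),\val(X)\}\ge\val(y)-0.299n$ in the perturbed instance. Lemma~\ref{lem:FL} costs a further factor of $1+\eps$ in the NSW, and Lemma~\ref{lem:norm} costs $(1+\eps)(1+3\eps)$. The total is $e^{0.299}(1+\eps)^2(1+3\eps)<1.3492$. The remaining slack covers the evaluation of $\eta$ and of the logarithms to polynomially many bits.
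\end{proof}

It remains to prove Lemma~\ref{lem:main}. We begin by making the last term of $\Psi^*$ linear in $\hat y$. Define functions $a$ and $d$ on $[0,U]$ by
\[ (a(u),d(u))=(su,\ 0)\ \text{ for } u\le\eta, \qquad (a(u),d(u))=(0.03u,\ 0.24u)\ \text{ for } u\ge1, \]
and by affine interpolation on $[\eta,1]$. Let $\gamma_{iS}=p(S\cap T_i)/u_i$, with $\gamma_{iS}=0$ if $u_i=0$.

\begin{lemma}\label{lem:block}
For every agent $i$,
\[ \textstyle \sum_{j\in T_i}p_jP(q_i,x_j)\ \le\ (1-q_i)\,a(u_i)+\sum_S\hat y_{iS}\bigl((1-\gamma_{iS})\,su_i+\gamma_{iS}\,d(u_i)\bigr). \]
\end{lemma}
\begin{proof}
We claim that, for $(a_0,d_0)=(s,0)$ and for $(a_0,d_0)=(0.03,0.24)$,
\begin{equation}\label{eq:P}
P(q,x)\le a_0(1-q)+s(q-x)+d_0x \qquad (0\le x\le q\le1).
\end{equation}
Since $P$ is convex in $x$, it suffices to check $x=0$ and $x=q$. We have $P(q,0)=sq$, which settles the first case. The function $\psi(q)=P(q,q)=(1-q)(e^{q-1}-e^{-1})$ is at most $s(1-q)$. It is also concave, because $\psi''(q)=-(1+q)e^{q-1}$. Its tangent at $q=0.32$ takes the values $0.028\ldots$ at $0$ and $0.234\ldots$ at $1$. Hence $\psi(q)\le0.03(1-q)+0.24q$, and the claim follows.

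If $u_i=0$, the lemma is trivial. Otherwise $(a(u_i),d(u_i))/u_i$ is a convex combination of the two pairs, so it satisfies \eqref{eq:P} as well. Multiply by $p_j$ and sum over $j\in T_i$, using $\sum_{j\in T_i}p_jx_j=u_i\sum_S\hat y_{iS}\gamma_{iS}$.
\end{proof}

Next we choose Lagrange multipliers for the items. Let
\[ f(t)=\begin{cases}\tau t,& 0\le t\le1/\tau,\\ 1+\ln(\tau t),& t\ge1/\tau,\end{cases} \qquad g(t)=f(t)-\varphi\ln t,\qquad \bar g(t)=\max\{g(1),g(t)\}. \]
The function $f$ is increasing and concave with $f(0)=0$, so it is subadditive. It satisfies $\ln t\le K+f(t)$, with equality for $t\ge1/\tau$. The function $g$ first decreases and then increases, so $g\le\bar g(t)$ on $[1,t]$. Item $j$ receives the multiplier $f(p_j)$. This equals $\tau p_j$ for $j\notin B$, because $U<1/\tau$. Define
\[ \nu_{iS}=\ln v_i(S)-\sum_{j\in S}f(p_j), \qquad
\kappa_i=\begin{cases}K+\bar g(p_{\ell_i})-\lambda\ln p(A_i),& i\text{ rich},\\ -\lambda\ln u_i,& i\text{ modest}.\end{cases} \]
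The loss that we will charge to agent $i$ is $L_i$ when she is matched, and $L_{iS}$ when she uses the open configuration $S$, where
\begin{align*}
L_i&=\kappa_i+\tau u_i+\varphi\xi_i+\varphi c\,a(u_i),\\
L_{iS}&=\kappa_i+\tau u_i+\nu_{iS}-\varphi b_i-\beta G_{iS}+\varphi c\bigl((1-\gamma_{iS})\,su_i+\gamma_{iS}\,d(u_i)\bigr).
\end{align*}
The following lemma is proved in Appendix~\ref{app:calc} by elementary calculus.

\begin{lemma}\label{lem:calc}
For every agent $i$ and every open configuration $S$ of $i$, we have $L_i\le0.299$ and $L_{iS}\le0.299$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
The item constraints of the LP imply that
\begin{equation}\label{eq:lag}
\val(y)\ \le\ \tau\sum_iu_i+\sum_{j\in B}f(p_j)+\sum_{i,S}y_{iS}\nu_{iS}.
\end{equation}
Split each $y_{iS}$ into the parts $\theta_iy_{iS}$ and $(1-\theta_i)y_{iS}$. The first part equals $\hat y_{iS}$ if $S$ is open, and it contributes to $z_{ij}$ if $S$ is anchored at $j$. The second part is nonzero only for rich $i$, and it contributes to $z_{i\ell_i}$. These contributions add up to exactly $z$. We claim that, whenever a part of $y_{iS}$ contributes to $z_{ij}$,
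\begin{equation}\label{eq:edge}
\nu_{iS}-\varphi\ln v_{ij}\ \le\ K-f(p_j)+\bar g(p_j).
\end{equation}
By subadditivity, $\nu_{iS}\le K-\sum_{j'\in S}\bigl(f(p_{j'})-f(v_{ij'})\bigr)$, and every term of this sum is nonnegative. For a part of the first kind, we keep only the term $j'=j$ and use $1\le v_{ij}\le p_j$. For a part of the second kind, we use $\nu_{iS}\le K$ and $v_{ij}=p_j$. This proves \eqref{eq:edge}.

Since $\sum_iz_{ij}=1$ for every $j\in B$, substituting \eqref{eq:edge} in \eqref{eq:lag} yields
\[ \val(y)-\varphi\sum_{i,j}z_{ij}\ln v_{ij}\ \le\ \tau\sum_iu_i+\sum_{j\in B}\bigl(K+\bar g(p_j)\bigr)+\sum_{i,S}\hat y_{iS}\nu_{iS}. \]
Now subtract $\lambda\val(A)=\lambda\sum_i\ln p(A_i)$ and the remaining terms of $\varphi\Psi^*$ from both sides. Assign the term of each large item $\ell_i$ to agent $i$, and apply Lemma~\ref{lem:block}. We obtain
\[ \val(y)-\lambda\val(A)-\varphi\Psi^*\ \le\ \sum_i\Bigl((1-q_i)L_i+\sum_S\hat y_{iS}L_{iS}\Bigr). \]
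For each agent the coefficients are nonnegative and sum to $1$, so Lemma~\ref{lem:calc} completes the proof.
\end{proof}

\section{Discussion}

We have not determined the integrality gap of the configuration LP, which is now known to lie between $2^{1/4}\approx1.189$ \cite{BFH26} and $1.35$. The main open question is whether the lower bound is the truth. We have no matching lower bound for Algorithm~\ref{alg:main}, and its analysis has visible slack. Each contested item is credited with probability only $1-1/e$. Moreover, the equilibrium is computed without regard to the LP solution, so we must allow for rich agents with small reserves whom the LP wants to leave unmatched. An equilibrium chosen with the guidance of the LP might avoid this loss.

The restriction to agents of equal weight is essential for our result, because the gap of the weighted configuration LP is exactly $e^{1/e}$ \cite{FL25,BFH26}. A better factor for the weighted problem would need a stronger relaxation or a different approach.

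\appendix

\section{Proof of Lemma~\ref{lem:norm} (Normalizing the Equilibrium)}\label{app:norm}

Take $v'$, $A$ and $p$ from Lemma~\ref{lem:BKV}. If some bundle were empty, then every bundle would contain at most one item. There would then be fewer than $n$ items, contradicting the existence of an allocation with positive NSW. So we may scale the prices to get $\min_ip(A_i)=1$. Divide the values of each agent $i$ by $\max_jv'_{ij}/p_j$, which is positive. The first two conditions of \eqref{eq:eq} now hold.

Let $\ell_i$ be a most expensive item of $A_i$. Then $r_i=p(A_i\setminus\{\ell_i\})\le1+3\eps$. For every $i$ with $r_i>1$ and every $j\in A_i\setminus\{\ell_i\}$, divide $p_j$ and all the agents' values for $j$ by $r_i$. This preserves the first two conditions and establishes the third. \qed

\section{Proof of Lemma~\ref{lem:calc} (Bounds for a Single Agent)}\label{app:calc}

We drop the subscripts of $u_i$, $\kappa_i$, $Y_{iS}$ and $\gamma_{iS}$, and write $\ln^+u=\max\{\ln u,0\}$. To six decimal places,
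\begin{gather*}
\eta=0.548812,\quad \beta=0.290775,\quad \mu=0.464465,\quad \varphi c=0.276,\\
K=0.237874,\quad \ln U=0.993252,\quad -1-\ln\mu=-0.233132.
\end{gather*}

\subsection{The term $\kappa$}

We claim that every agent satisfies
\begin{equation}\label{eq:kappa}
\kappa\ \le\ -\lambda\ln^+u+0.06\max\{\eta-u,\,0\}.
\end{equation}
For a modest agent this holds with equality. For a rich agent, let $w=p_{\ell_i}$, so that $u\le1$, $w+u>U$, and $\kappa=K+\max\{g(1),g(w)\}-\lambda\ln(w+u)$.

The function $D(t)=K+g(t)-\lambda\ln U$ is convex on $[1,U]$, and
\[ D(1)<-0.008,\qquad D(U-\eta)<-0.026,\qquad D(U)<0.028 . \]
Hence $D\le0$ on $[1,U-\eta]$. For $u\le\eta$, we get $D(U-u)\le0.028(1-u/\eta)\le0.06(\eta-u)$.

If $\bar g(w)=g(1)$, then $\kappa\le D(1)<0$. It remains to bound $K+g(w)-\lambda\ln(w+u)$. For $w\ge1/\tau$, this equals $\lambda\ln w-\lambda\ln(w+u)\le0$. On $[U-u,1/\tau]$ it is convex in $w$, so it is at most $\max\{D(U-u),0\}$. This proves \eqref{eq:kappa}.

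\subsection{The loss of a matched agent}

If the agent is rich and $u\le\eta$, then $L_i\le0.06(\eta-u)+\mu u\le\mu\eta<0.255$.

If she is rich and $u\in[\eta,1]$, then $L_i\le\tau u+\varphi c\,a(u)$. This bound is affine in $u$, and it equals $\mu\eta$ at $u=\eta$ and $0.29828$ at $u=1$.

If she is modest, then
\[ L_i=0.29828\,u-\lambda\ln u+\varphi\max\{0,\ c(u-1)-\ln u\}. \]
This is convex in $u$. It equals $0.29828$ at $u=1$ and is less than $0.2814$ at $u=U$.

\subsection{The loss of an unmatched agent}

Let $S$ be open. Let $o=v_i(S\cap T_i)=\gamma u$ and $t=v_i(S\cap B)$, so that $v_i(S)=Y+o+t$. Every $j\in S\cap B$ has $v_{ij}<1$ and $f(p_j)\ge1.7\tau=0.493>\mu$. Therefore
\[ \nu_{iS}\le\ln(Y+o+t)-\tau(Y+o)-\mu t . \]
If $u\ge\eta$, then $b_i=\ln u$, and \eqref{eq:kappa} gives $L_{iS}\le F(u,Y,o,t)$, where
\begin{align*}
F(u,Y,o,t)={}&\ln(Y+o+t)-\tau(Y+o)-\mu t-\beta\min\{cY,\ \ln(1+Y/u)\}\\
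&+\mu u-\beta c\,o+\varphi c\,\frac{o}{u}\,d(u)-\varphi\ln u-\lambda\ln^+u .
\end{align*}
If $u<\eta$, then $d(u)=d(\eta)=0$, $\bar u_i=\eta$ and $b_i=\ln\eta-c(\eta-u)$. In this case
\[ L_{iS}\le F(\eta,Y,o,t)+(0.06+\varphi c-\mu)(\eta-u)\le F(\eta,Y,o,t). \]
It thus suffices to prove that $F\le0.299$ whenever $u\in[\eta,U]$, $o\in[0,u]$, $Y,t\ge0$ and $Y+o+t>0$. We have $F=\max\{F_1,F_2\}$, where $F_1$ and $F_2$ are obtained by replacing the minimum with its first and its second argument, respectively.

\paragraph{Bounding $F_1$:}
Let $V=Y+o+t$. Since $\mu=\tau+\beta c$, the first three variables enter only through $\ln V-\mu V$ and $o/u$. Using $\ln V-\mu V\le-1-\ln\mu$ and $o\le u$, we get
\[ F_1\le E_1(u):=-1-\ln\mu+\mu u+\varphi c\,d(u)-\varphi\ln u-\lambda\ln^+u . \]
The function $E_1$ is convex on $[\eta,1]$ and on $[1,U]$. So it is enough to evaluate it at $u\in\{\eta,1,U\}$.

\paragraph{Bounding $F_2$:}
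For fixed $u$, $o$ and $Y+t$, the function $F_2$ is convex in $Y$. We may therefore assume that $Y=0$ or $t=0$. If $Y=0$, then $F_2=F_1$. If $t=0$, put $V=Y+o$ and $o=\gamma u$. Then
\[ F_2=\ln V-\tau V-\beta\ln\bigl(V+(1-\gamma)u\bigr)+\mu u-\gamma\bigl(\beta cu-\varphi c\,d(u)\bigr)-(\varphi-\beta)\ln u-\lambda\ln^+u . \]
We bound this expression for all $V>0$, $\gamma\in[0,1]$ and $u\in[\eta,U]$. It is convex in $\gamma$. As $\varphi>\beta$, it is also convex in $u$ on each of $[\eta,1]$ and $[1,U]$. So we may assume that $\gamma\in\{0,1\}$ and $u\in\{\eta,1,U\}$.

For $\gamma=1$, the maximum over $V$ is attained at $V=(1-\beta)/\tau$, and it equals
\[ E_2(u):=(1-\beta)\Bigl(\ln\frac{1-\beta}{\tau}-1\Bigr)+\tau u+\varphi c\,d(u)-(\varphi-\beta)\ln u-\lambda\ln^+u . \]
For $\gamma=0$, the expression is concave in $V$, because $\beta<1$. Its maximum is attained at the positive root $V_u$ of $\tau V^2+(\tau u+\beta-1)V-u=0$, and it equals
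\[ E_3(u):=\ln V_u-\tau V_u-\beta\ln(V_u+u)+\mu u-(\varphi-\beta)\ln u-\lambda\ln^+u . \]

The table lists the nine values that remain to be checked, rounded up.
\begin{center}
\begin{tabular}{c|cc|ccc}
$u$ & $d(u)$ & $V_u$ & $E_1(u)$ & $E_2(u)$ & $E_3(u)$\\ \hline
$\eta$ & $0$ & $2.619\ldots$ & $0.2978$ & $0.1858$ & $0.2245$\\
$1$ & $0.24$ & $2.715\ldots$ & $0.2976$ & $0.2813$ & $0.2944$\\
$U$ & $0.648$ & $2.926\ldots$ & $0.2066$ & $0.1825$ & $0.2725$
\end{tabular}
\end{center}
All of them are below $0.299$, which completes the proof. \qed

\end{document}
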